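\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\w}{\wedge}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Systems of four symplectic forms]{Systems of four symplectic forms\\ on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Riemannian $4$-manifolds carrying four orthonormal symplectic forms, three of them anti-selfdual and one selfdual. We classify the systems whose Nijenhuis tensor has integrable image, finding a new family without infinitesimal automorphisms, and show that all others lie in a non-empty finite-dimensional family. The complete ones are flat. More generally, every complete Ricci-flat almost K\"ahler $4$-manifold is K\"ahler.
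\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
How much of a Riemannian metric is fixed by a system of orthonormal symplectic forms depends sharply on the number of forms. In dimension four, three anti-selfdual ones only say that the metric is hyperK\"ahler. Chiossi and Nagy \cite[Theorem 1.1]{CN} proved that adding two selfdual ones, to make a \emph{closed $5$-frame}, leaves a single non-flat local model: a metric on $\R^+\times Nil^3$ with a tri-holomorphic Killing vector field. They pointed out that the intermediate case is harder, and left it open.

That case is the subject of this note. A \emph{closed $4$-frame} on a connected, oriented Riemannian manifold $(M^4,g)$ consists of closed, pairwise orthogonal forms
$$
\omega_1,\omega_2,\omega_3\in\Lambda^-,\qquad \omega_4\in\Lambda^+,
$$
which we normalise to have length $\sqrt2$. Thus $g$ is hyperK\"ahler, and $\omega_4=g(I\cdot,\cdot)$ is an almost K\"ahler structure of the opposite orientation. Locally, up to the sign of $\omega_3$, there is a unitary coframe $\theta^1,\theta^2$ of $(1,0)$-forms for $I$ with
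\begin{equation}\label{frame}
\begin{gathered}
\omega_1=\tfrac i2(\theta^1\w\bar\theta^1-\theta^2\w\bar\theta^2),\qquad
\omega_2+i\omega_3=\theta^1\w\bar\theta^2,\\
\omega_4=\tfrac i2(\theta^1\w\bar\theta^1+\theta^2\w\bar\theta^2).
\end{gathered}
\end{equation}
Unless $g$ is flat, the Nijenhuis tensor of $I$ is non-zero on a dense open set, and there its image is a rank-two distribution $\cN$. Our first result is the following.

\begin{teo}\label{main}
Let $(M^4,g)$ be non-flat and carry a closed $4$-frame.
\begin{itemize}
\item[(i)] Suppose $\cN$ is integrable. Around each point of a dense open set there are co-ordinates $z\in\C$, $s,t\in\R$ and a non-constant holomorphic function $h(z)$ such that, up to a constant rotation in $O(3)$, the frame is \eqref{frame} with either
\begin{equation*}\tag{a}
\theta^1=\sqrt r\,dz,\qquad \theta^2=\frac{ds+\bar h\,dt}{\sqrt r},\qquad r=\Im h,
\end{equation*}
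or $\theta^1=z\theta^2+\sqrt r\,dz$, $\theta^2=\sigma/\sqrt r$, where
\begin{equation*}\tag{b}
r=t\Re h,\qquad \sigma=\tfrac12(\bar h\,dt+it\,ds),
\end{equation*}
or, for a real constant $\gamma$,
\begin{equation*}\tag{c}
\begin{split}
r&=e^{\gamma s}\bigl(t+\Re(he^{is})\bigr),\\
\sigma&=\tfrac12(\gamma-i)\,e^{\gamma s}\bigl((t+\bar he^{-is})\,ds+i\,dt\bigr).
\end{split}
\end{equation*}
Conversely, these formulas define non-flat closed $4$-frames on $\{r>0\}$ with $\cN=\ker dz$. No non-zero vector field preserves a frame of type {\rm(c)}.
\item[(ii)] Suppose $\cN$ is not integrable. Around any point where the Frobenius condition fails, the frame is determined up to isomorphism by the values at that point of the Nijenhuis tensor and of its first seven covariant derivatives. Frames of this kind exist.
\end{itemize}
\end{teo}

In particular the general closed $4$-frame depends on one holomorphic function of one variable, and outside the families (a)--(c) only finitely many parameters remain.

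The first example is due to Nurowski and Przanowski \cite{NP}. It is (a) with $h$ linear, and it underlies the $5$-frames of \cite{CN}. Family (a) is Tod's construction, which Armstrong \cite{Arm} characterised by $\omega_4$ being an eigenform of $W^+$. Family (b) was found by Apostolov, Calderbank and Gauduchon \cite[Example 2]{ACG}. Both come from the Gibbons--Hawking Ansatz, and as far as we know they were the only examples. Family (c) shows that the symmetry of closed $5$-frames does not survive the loss of one form. We do not list the finite-dimensional family in (ii); this is what separates the theorem from a complete local classification.

The proof rests on a second-order identity for the torsion of the canonical Hermitian connection, derived in section \ref{sec:torsion}. The identity only requires Ricci-flatness, and it settles the global problem entirely.

\begin{teo}\label{complete}
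A complete Ricci-flat almost K\"ahler $4$-manifold is K\"ahler. In particular, a complete metric with a closed $4$-frame is flat.
\end{teo}

For compact manifolds this is part of Sekigawa's theorem \cite{Sek} on the Goldberg conjecture. In the non-compact case it was known for ALE and ALF metrics, by Ghosh \cite{Gh}, and for metrics containing a line, by Nguyen, Ning and Pusey-Nazzaro \cite{NNP}; Xie \cite{Xie} proved the analogue for gradient shrinking solitons. We assume nothing on curvature decay, volume growth or topology. The number four is optimal, as there are complete non-flat hyperK\"ahler $4$-manifolds.

\section{Two-forms and coframes}\label{sec:forms}

\noindent
A closed orthonormal basis of $\Lambda^-$ is parallel \cite[Lemma 6.8]{Hit}, so the metric of a closed $4$-frame is Ricci-flat. It is therefore real-analytic in harmonic co-ordinates \cite[Theorem 5.26]{Bes}, and so are the harmonic forms $\omega_k$.

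The coframe in \eqref{frame} is unique up to a \emph{gauge} change $\theta^a\mapsto e^{i\chi}\theta^a$. Acting on it by a constant matrix in $SU(2)$ rotates $\omega_1,\omega_2,\omega_3$. Conversely, a complex coframe defines a closed $4$-frame exactly when
\begin{equation}\label{closed}
d(\theta^a\w\bar\theta^b)=0,\qquad a,b=1,2.
\end{equation}

Frames with a symmetry are easy to describe. Let $U>0$ be harmonic on a domain in $\R^3$, and $\eta=du+\Theta$ with $d\Theta=\star dU$. The Gibbons--Hawking metric \cite{GH} is $U|dx|^2+U^{-1}\eta^2$, with K\"ahler forms $dx_k\w\eta+U\star dx_k$. If $S$ is a function on the domain with $|dS|=1$, then
\begin{equation}\label{GH}
\omega_4=dS\w\eta-U\star dS
\end{equation}
has length $\sqrt2$ and the opposite duality. Moreover
$$
d\omega_4=-\bigl(2\langle dU,dS\rangle+U\Delta S\bigr)\,dx_1\w dx_2\w dx_3 ,
$$
so we obtain a closed $4$-frame precisely when $US$ is harmonic. Such pairs $(U,S)$ are the simple progressive waves of Friedlander \cite{Fr}. Plane waves give family (a), and spherical waves give (b).

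\begin{ex}\label{cyl}
In cylindrical co-ordinates $(\rho,\vartheta,x_3)$, with $|\vartheta|<\pi$ and $x_3>0$, take
$$
S=\rho,\qquad U=x_3\,\rho^{-1/2}\cos(\vartheta/2).
$$
Both $U$ and $US$ are harmonic, being $x_3\Re(x_1+ix_2)^{\mp1/2}$. We will see that $\cN$ is not integrable for this frame.
\end{ex}

\section{The torsion of the canonical connection}\label{sec:torsion}

\noindent
In this section $(M^4,g,I)$ is any Ricci-flat almost K\"ahler manifold, and $\theta^1,\theta^2$ any local unitary coframe. We sum over repeated indices and set $E=\theta^1\w\theta^2$.

Write the matrix of the canonical Hermitian connection as $\Gamma-\varphi\,\mathrm{Id}$, with $\Gamma$ valued in $\mathfrak{su}(2)$ and $\varphi$ imaginary. Its torsion has type $(0,2)$ and is a constant multiple of the Nijenhuis tensor:
\begin{equation}\label{str}
D\theta^a:=d\theta^a+\Gamma^a_b\w\theta^b-\varphi\w\theta^a=A^a\bar E .
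\end{equation}
The form $\Gamma$ induces the Levi-Civita connection on $\Lambda^-$. As $g$ is Ricci-flat, its curvature $\Omega$ is $W^-$, cf.\ \cite[Lemma 3.1]{CN}. Hence $\Omega$ is a primitive $(1,1)$-form, and $\Omega^a_b\w\theta^b=0$ by the algebraic Bianchi identity for $W^-$.

A quantity $\psi$ has \emph{weight} $w$ if a gauge change multiplies it by $e^{iw\chi}$. We then put
$$
D\psi=d\psi+\Gamma\cdot\psi-w\varphi\psi=(X_a\psi)\,\theta^a+(Y_a\psi)\,\bar\theta^a ,
$$
and use $X_a,Y_a$ for the dual frame as well. The $A^a$ have weight $3$. Set
\begin{gather*}
B^a=\ov{A^a},\qquad \cA=A^aX_a,\qquad \cB=B^aY_a,\qquad N^a_b=Y_bA^a,\\
\alpha=\alpha_a\theta^a=A^1\theta^2-A^2\theta^1 .
\end{gather*}
Where $A\ne0$, the distribution $\cN=\ker\alpha$ has complexification spanned by $\cA$ and $\cB$.

\begin{lema}\label{ids}
There is a function $Q$ of weight $2$ such that
\begin{gather}
d\varphi=-\alpha\w\bar\alpha+Q\bar E-\bar QE,\label{dphi}\\
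X_cA^a=-Q\delta^a_c,\qquad X_cQ=-\cB\alpha_c+3\bar Q\alpha_c,\label{XA}\\
K:=3\cB Q+3\cA\bar Q-N^a_b\ov{N^b_a}-8|Q|^2=0.\label{K}
\end{gather}
\end{lema}

\begin{proof}
We have $DE=\alpha\w\bar E$ and $A^aE=-\alpha\w\theta^a$. Differentiating \eqref{str} therefore gives
$$
(d\varphi+\alpha\w\bar\alpha)\w\theta^a+DA^a\w\bar E=0 .
$$
Let $Q\bar E$ be the $(0,2)$-part of $d\varphi$. The components of type $(2,1)$ and $(1,2)$ yield \eqref{dphi} and the first formula in \eqref{XA}.

Next, $D^2\psi=\Omega\cdot\psi-w\psi\,d\varphi$ translates into
\begin{equation}\label{comm}
\begin{gathered}
{}[X_a,Y_b]\psi=w\alpha_a\bar\alpha_b\psi+\Omega_{a\bar b}\cdot\psi,\\
[X_1,X_2]\psi=-\cB\psi+w\bar Q\psi,\qquad [Y_1,Y_2]\psi=-\cA\psi-wQ\psi .
\end{gathered}
\end{equation}
Applied to $\psi=A^a$, these give the second formula in \eqref{XA} and
\begin{equation}\label{XN}
X_cN^a_b=-\delta^a_c\,Y_bQ+3\alpha_c\bar\alpha_bA^a+\Omega^a_{d\,c\bar b}A^d .
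\end{equation}
The last term is trace-free in $(c,b)$ because $\Omega$ is primitive. It is trace-free in $(a,c)$ because $\Omega^a_{d\,c\bar b}$ is symmetric in $(d,c)$ and trace-free in $(a,d)$. Since $\alpha_aA^a=0$, we get $X_aN^a_b=-2Y_bQ$.

Finally, \eqref{XA} and $X_aB^b=\ov{N^b_a}$ give
$$
[X_1,X_2]Q=X_a(-\cB A^a+3\bar QA^a)=-N^a_b\ov{N^b_a}+2\cB Q+3\cA\bar Q-6|Q|^2 .
$$
By \eqref{comm} this equals $-\cB Q+2|Q|^2$, which proves \eqref{K}.
\end{proof}

Identity \eqref{K} is a form of the local obstruction behind Sekigawa's integral formula; see \cite[Proposition 2.1]{ADM}, and the account of Armstrong's work in \cite[\S4]{AD}.

For a closed $4$-frame we always use the coframe \eqref{frame}, for which $\Gamma=0$. If $I$ is integrable then $A$, $Q$ and $d\varphi$ vanish, so $d\theta^a=0$ in a suitable gauge and $g$ is flat. Conversely, if $g$ is flat, the Bochner formula makes $\omega_4$ parallel. By analyticity, then, $A\neq0$ on a dense open set whenever $g$ is not flat.

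\section{Proof of theorem \ref{main}}\label{sec:proof}

\noindent
We work where $A\ne0$. The gauge-invariant ratio $\zeta=A^1/A^2\in\C P^1$ is a kind of Gauss map of the frame. We may assume it finite after a constant rotation.

From $D\alpha=-2QE+N^1_b\bar\theta^b\w\theta^2-N^2_b\bar\theta^b\w\theta^1$ we obtain
\begin{equation}\label{frob}
d\alpha(\cB,\cA)=A^2\,\cB A^1-A^1\,\cB A^2 .
\end{equation}
So $\cN$ is integrable exactly when $\cB\zeta=0$. The key observation is that this single equation forces $\zeta$ to be $I$-holomorphic.

\begin{pro}\label{gauss}
If $\cN$ is integrable then $Y_b\zeta=0$ for $b=1,2$, and consequently
\begin{equation}\label{dzeta}
d\zeta=-\frac{Q}{A^2}\,(\theta^1-\zeta\theta^2).
\end{equation}
\end{pro}

\begin{proof}
By \eqref{frob} there is a function $\tau$ with $\cB A^a=\tau A^a$. Also $\cA\zeta=0$ by \eqref{XA}, so $\zeta$ is constant on each leaf $L$ of $\cN$. Fix $L$, and rotate so that $A^1=0$ along $L$.

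Then $\theta^1$ and $d\varphi$ restrict to zero on $L$. In a suitable local gauge $\varphi|_L=0$, and $\theta^2|_L=dv$ for a complex co-ordinate $v$ on $L$. Write $A$ for $A^2$ and put $\nu=N^1_1$. Along $L$ we have $N^1_2=0$, and we must show $\nu=0$.

Along $L$,
$$
\tau=\bar AA_{\bar v}/A,\qquad N^a_b\ov{N^b_a}=|\nu|^2+|\tau|^2 .
$$
Applying $X_1$ to $\cB A^1=\tau A^1$ and using \eqref{XN} gives
\begin{equation}\label{BQ}
\cB Q=\tau Q+|\nu|^2 .
\end{equation}
Hence \eqref{K} becomes
\begin{equation}\label{KL}
|\tau-3\bar Q|^2=|Q|^2+5|\nu|^2 .
\end{equation}
By \eqref{XA}, $A_v=-Q$ and $Q_v=0$. The function $AQ_{\bar v}-QA_{\bar v}$ is therefore anti-holomorphic, and it equals $|\nu|^2A/\bar A$ by \eqref{BQ}.

Suppose $\nu\ne0$ on an open subset of $L$. There we can write $AQ_{\bar v}-QA_{\bar v}=F^2$, with $F$ anti-holomorphic and nowhere zero. As $|\nu|^2=|A|^2(F/A)^2$, the function $P=A/F$ is real and $|\nu|=|F|$. Since $P_{vv}=0$, it is a polynomial of degree at most one in each of $v,\bar v$. With $G=F_{\bar v}/F$ we find
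$$
Q=-FP_v,\qquad \tau=\bar F(P_{\bar v}+GP),\qquad |P_v|^2-PP_{v\bar v}=1,
$$
the last equation being the definition of $F$. Now \eqref{KL} reads $|4P_{\bar v}+GP|^2=|P_v|^2+5$, that is
$$
-\frac{10}{P}=15P_{v\bar v}+8\Re(GP_v)+|G|^2P .
$$
The right-hand side is a finite sum of products of a holomorphic and an anti-holomorphic function. Treating $v,\bar v$ as independent and fixing $\bar v$, the functions $\partial_{\bar v}^j(1/P)$, $j\ge0$, must then span a finite-dimensional space. But they are non-zero multiples of $(P_{\bar v}/P)^j/P$, and $(P_{\bar v}/P)_v=-1/P^2\ne0$, so they are linearly independent. This contradiction shows $\nu=0$.

Formula \eqref{dzeta} now follows from \eqref{XA}.
\end{proof}

In the next two subsections $\cN$ is integrable. By analyticity $Q$ is either identically zero or non-zero on a dense open set.

\subsection{The case $Q=0$}
This case is covered by \cite{Arm}, but a direct argument is short. By \eqref{dzeta} we may take $A^1\equiv0$. Write $A=A^2$. Then \eqref{K} gives $N^2_2=0$, so
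\begin{gather*}
d\theta^1=\varphi\w\theta^1,\qquad d\theta^2=\varphi\w\theta^2+A\,\bar\theta^1\w\bar\theta^2,\\
d\varphi=-|A|^2\theta^1\w\bar\theta^1,\qquad dA=3A\varphi+N^2_1\bar\theta^1 .
\end{gather*}
The form $d\varphi$ descends to the local leaf space $\Sigma$ of $\cN$. Choose the gauge so that $\varphi$ descends too; then so do $\theta^1$ and $A$.

The equations above make the real-linear system
$$
dp=p\,\varphi+A\bar p\,\bar\theta^1
$$
completely integrable on $\Sigma$. For two solutions $p,q$ the function $\Im(p\bar q)$ is constant, and we choose them so that it equals $1$. Write $\theta^2=p\,\xi_1+q\,\xi_2$ with $\xi_1,\xi_2$ real. The equation for $d\theta^2$ says that $\xi_1=ds$ and $\xi_2=dt$ locally.

The forms $\bar p\theta^1$ and $\bar q\theta^1$ are closed, so they equal $dz$ and $h\,dz$ with $h$ holomorphic. Then $|p|^2\Im h=1$, and a gauge change making $p>0$ produces (a). The function $h$ is not constant since $A\neq0$.

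\subsection{The case $Q\ne0$}
Put $z=\zeta$. As $-A^2/Q$ has weight $1$, there is a unique gauge in which it is positive; call it $\sqrt r$, and set $\sigma=\sqrt r\,\theta^2$. By \eqref{dzeta}, $\theta^1=z\theta^2+\sqrt r\,dz$. For a coframe of this form, \eqref{closed} is equivalent to
\begin{equation}\label{three}
\begin{gathered}
d\Bigl(\frac{\sigma\w\bar\sigma}{r}\Bigr)=0,\qquad
\Bigl(d\sigma+\frac{\sigma\w\bar\sigma}{r}\Bigr)\w d\bar z=0,\\
(dr-\sigma-\bar\sigma)\w dz\w d\bar z=0 .
\end{gathered}
\end{equation}
The last two equations show that, on the leaves $z=\text{const}$, the form $\sigma/r$ is closed with real part $\frac12d\log r$. Hence there are complex co-ordinates $(z,v)$ and functions $m,n$ with
$$
r=e^{v+\bar v},\qquad \sigma=r\,(dv+n\,dz-\bar m\,d\bar z).
$$
We are free to add to $v$ an imaginary function of $z,\bar z$.

Let a prime on $m$ or $n$ denote $\partial_v$. The second equation in \eqref{three} becomes $n_{\bar v}=0$ and $m=n+n'$. Moreover
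\begin{equation}\label{minv}
d\sigma\equiv-\ov{m'}\;\bar\sigma\w d\bar z\pmod{dz,\ \sigma},
\end{equation}
so $m'\ne0$, because $A^2\neq0$. The kernel of $\sigma\w\bar\sigma$ is spanned by
$$
Z=\partial_z-n\,\partial_v+m\,\partial_{\bar v}
$$
and $\bar Z$. It is integrable by the first equation in \eqref{three}. Thus $[Z,\bar Z]=0$, which means
\begin{equation}\label{flat}
\bar m_z+n_{\bar z}+m\,\ov{m'}+\bar m\,n'=0 .
\end{equation}

Applying $\partial_v\partial_{\bar v}$ gives $\ov{m''}/\ov{m'}=-n''/m'$. One side is anti-holomorphic in $v$ and the other holomorphic, so
$$
m''=km',\qquad n''=-\bar km'
$$
for some function $k(z,\bar z)$. Then $n'=m'-n''=(1+\bar k)m'$. Differentiating this we get $k+\bar k+|k|^2=0$, that is $|1+k|=1$.

Write $m'=ce^{kv}$ with $c=c(z,\bar z)\ne0$. The $v$-derivative of \eqref{flat} is
\begin{equation}\label{flat1}
\bigl((1+\bar k)\,c\,e^{kv}\bigr)_{\bar z}+c\,e^{kv}\bigl(\ov{m'}-\bar k\bar m\bigr)=0 .
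\end{equation}
Here $\ov{m'}-\bar k\bar m$ does not depend on $v,\bar v$, so the coefficient of $ve^{kv}$ gives $k_{\bar z}=0$. Being holomorphic with values in a circle, $k$ is constant.

\smallskip
\emph{Suppose $k=0$.} Then $m=cv+m_0(z,\bar z)$ and $n=m-c$, while \eqref{flat1} reads $c_{\bar z}=-|c|^2$. It follows that $c\,dz+\bar c\,d\bar z$ is closed, say equal to $d\log H$, and that $H_{z\bar z}=0$. Thus $H=\Re h$ with $h$ holomorphic and non-constant. Put
$$
t=r/H,\qquad s=-iH(v-\bar v)+\Im h\,\log t .
$$
Then $Zt=0$, and $Zs$ depends on $z,\bar z$ only. Since $[Z,\bar Z]=0$, we can subtract from $s$ a real function of $z,\bar z$ to get $Zs=0$. Now $\sigma$ is a combination of $ds$ and $dt$, and it equals $r\,dv$ on the leaves. This gives (b).

\smallskip
\emph{Suppose $k\ne0$.} Then $k=2i/(\gamma-i)$ for a real number $\gamma$. With $f=c/k$,
$$
m=fe^{kv}+m_0,\qquad n=(1+\bar k)fe^{kv}+m_0 ,
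$$
where $m_0=m_0(z,\bar z)$. Equations \eqref{flat1} and \eqref{flat} reduce to
$$
f_{\bar z}=-kf\bar m_0,\qquad (\bar m_0)_z+(m_0)_{\bar z}=0 .
$$
The second says that the imaginary form $m_0\,dz-\bar m_0\,d\bar z$ is closed. Absorbing it in $dv$, we may assume $m_0=0$, and then $f$ is holomorphic.

Define real functions $s,y$ by $v=\frac12(\gamma-i)(s+iy)$, so that $kv=is-y$ and $r=e^{\gamma s+y}$. Since $-k(1+\bar k)=\bar k$,
$$
Z(kv)=Z(\bar k\bar v)=\bar kfe^{kv}.
$$
Hence $Zs=0$ and $Z(e^y)=-\bar kfe^{is}$. If $h$ is a holomorphic function with $dh=-2\bar kf\,dz$, then $t=e^y-\Re(he^{is})$ satisfies $Zt=0$. Again $\sigma$ is the combination of $ds,dt$ that equals $r\,dv$ on the leaves, and this gives (c).

\smallskip
Conversely, (a) satisfies \eqref{closed}, and (b), (c) satisfy \eqref{three}. For instance, in case (c) one has
$$
\frac{\sigma\w\bar\sigma}{r}=\frac i2(1+\gamma^2)\,e^{\gamma s}\,dt\w ds\equiv-d\sigma\pmod{d\bar z}.
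$$
In all three cases $d\theta^2$ has non-zero $(0,2)$-part where $dh\neq0$, and $\alpha$ is a multiple of $dz$.

For a frame of type (c), defining $y$ and $v$ as above reverses the computation and gives $m'=c(z)e^{kv}$ with $k\ne0$. Where $dh\neq0$, the objects $z,r,\sigma$ are canonically attached to the frame, and so is $m'$ by \eqref{minv}. A vector field preserving the frame annihilates $z$ and $m'$, hence $v$, and so it vanishes. This proves part (i).

\subsection{The non-integrable case}
Recall that $\Gamma=0$. We call \emph{basic jets} the components of the symmetrised derivatives $Y^jA$ and $Y^jQ$, of orders $j$ and $j+1$, together with their conjugates $X^jB$ and $X^j\bar Q$. The former have \emph{type $A$}, the latter \emph{type $B$}. By induction, \eqref{XA}, its conjugate and \eqref{comm} rewrite every iterated derivative of $A$ or $B$ as a universal polynomial in basic jets of no greater order.

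For constant $\lambda,\mu\in\C^2$ put
$$
X=\lambda^aX_a,\qquad Y=\mu^bY_b,\qquad \alpha_\lambda=\lambda^a\alpha_a,\qquad \partial_j=(X^jB^b)\,Y_b .
$$
In the next statement the coefficients of $\partial_j$ are frozen, that is, never differentiated.

\begin{lema}\label{top}
Let $l\ge6$ and $k=0,1,2,3$. Modulo a polynomial in basic jets of order at most $l+1$, the function $Y^lX^kK$ equals $Y^l$ applied to, respectively,
\begin{gather*}
3\partial_0Q,\qquad 4\partial_1Q-3\partial_0^2\alpha_\lambda,\qquad 5\partial_2Q-10\partial_0\partial_1\alpha_\lambda,\\
6\partial_3Q-(15\partial_0\partial_2+10\partial_1^2)\alpha_\lambda .
\end{gather*}
\end{lema}

\begin{proof}
In a monomial let $x,y$ count the letters $X,Y$, and let $p,q$ count the factors of type $A,B$. Here $Q=-\frac12X_aA^a$ contains one $X$, and $\bar Q$ contains one $Y$. The rewriting rules preserve $x+y+p+q$ and $y+2p-q$, and never decrease $p$. Every term of $K$ has $x=y=p=q=1$, so the monomials of $Y^lX^kK$ satisfy
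$$
x+y+p+q=k+l+4,\qquad y=l+2+q-2p,\qquad p\geq1 .
$$

The rules are also covariant under two independent copies of $SL(2,\C)$. The first acts on the indices of $X_a$ and $A^a$, the second on those of $Y_b$ and $B^b$. As $Y^lX^kK$ has degree $k$ in $\lambda$ and $l$ in $\mu$, the basic jets in any of its monomials carry, in total, at least $k$ indices of the first kind and $l$ of the second.

Subtract the number of indices of the first kind from $x+y+p+q$; the result is at most $l+4$. The factors $Y^jA$, $Y^jQ$, $X^jB$, $X^j\bar Q$ contribute $j$, $j+2$, $1$, $2$ to it. Thus a factor $Y^jA$ has $j+q\le l+4$, and a factor $Y^jQ$ has $j+q\le l+2$. Combined with $j\le y$, this bounds the order of any factor of type $A$ by $l+3-p$. The same count with indices of the second kind bounds the order of any factor of type $B$ by $k+4\le l+1$.

We may therefore discard all terms with $p\ge2$. The $Y_b$ then commute with each other and with the $X_a$, and $X\alpha_\lambda=0$. By \eqref{XA}, for $j\ge1$ the highest-order part of $X^jQ$ is $-\partial_{j-1}\alpha_\lambda$, and that of $X^jY_bA^a$ is $-\lambda^aY_bX^{j-1}Q$.

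The factor of type $A$ in any term of $X^kK$ thus has order at most two. Order two arises only from $3B^bY_bQ-(X_aB^b)Y_bA^a$, which by the Leibniz rule contributes
$$
\sum_{j=0}^k\Bigl[3\binom kj+\binom k{j+1}\Bigr]\,\partial_{k-j}X^jQ .
$$
To reach order $l+2$, all of $Y^l$ must fall on that factor. The formulas follow.
\end{proof}

Consider two frames with base points at which \eqref{frob} is non-zero. Suppose their basic jets agree there up to order $l+1$, for some $l\ge6$. Conjugating \eqref{frob} shows that $B$ and $XB$ are linearly independent for $\lambda=A$, hence for all $\lambda$ off a line. For such $\lambda$, the operators $\partial_0,\partial_1$ form a basis of the linear forms in $Y_1,Y_2$.

Regard the differences of the jets $Y^{l+2}\alpha_\lambda$ and $Y^{l+1}Q$ of the two frames as linear functionals $\mathfrak a,\mathfrak q$ on forms of degree $l+2$, $l+1$ in $Y_1,Y_2$. Since $K=0$ and $\mu$ is arbitrary, lemma \ref{top} gives, for every form $\Pi$ of degree $l$,
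\begin{gather*}
\mathfrak q(\partial_0\Pi)=0,\qquad
4\mathfrak q(\partial_1\Pi)=3\mathfrak a(\partial_0^2\Pi),\qquad
\mathfrak q(\partial_2\Pi)=2\mathfrak a(\partial_0\partial_1\Pi),\\
6\mathfrak q(\partial_3\Pi)=\mathfrak a\bigl((15\partial_0\partial_2+10\partial_1^2)\Pi\bigr).
\end{gather*}
Take $\Pi$ divisible by $\partial_0$ in the second and third equations. By the first, $\mathfrak a$ kills the multiples of $\partial_0^3$ and of $\partial_0^2\partial_1$, hence all multiples of $\partial_0^2$. The first two equations now give $\mathfrak q=0$. The third then shows that $\mathfrak a$ kills all multiples of $\partial_0$, and the fourth that $\mathfrak a=0$.

Using two independent values of $\lambda$, we conclude that the basic jets agree up to order $l+2$. By induction, agreement up to order $7$ implies agreement to all orders.

On the circle bundle of gauges, $(\theta^a,\bar\theta^a,\varphi)$ is an analytic coframe with structure equations \eqref{str} and \eqref{dphi}. For our two frames the structure functions have the same iterated derivatives at the base points. The two coframes therefore have the same Taylor series in exponential co-ordinates, and the frames are locally isomorphic.

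\smallskip
It remains to examine example \ref{cyl}. The forms
$$
\hat\theta^1=\sqrt U\,(\rho\,d\vartheta-i\,dx_3),\qquad \hat\theta^2=\sqrt U\,(d\rho+i\eta/U)
$$
are a unitary coframe for \eqref{GH}. It differs from the coframe \eqref{frame} by a unitary matrix depending only on $\vartheta$. Modulo $\hat\theta^1,\hat\theta^2$ we have $dx_3\equiv-i\rho\,d\vartheta$ and $\eta\equiv iU\,d\rho$, whence
$$
d\hat\theta^1\equiv\sqrt U\,d\rho\w d\vartheta,\qquad
d\hat\theta^2\equiv\frac{2(i\rho U_{x_3}-U_\vartheta)}{\sqrt U}\,d\rho\w d\vartheta .
$$
In this coframe, then,
$$
[\hat A^1:\hat A^2]=[\,1:\tan(\vartheta/2)+2i\rho/x_3\,].
$$
So $\zeta$ is not constant, and $\alpha(\partial_u)=\hat A^1\hat\theta^2(\partial_u)\ne0$. If $\cN$ were integrable, $d\zeta$ would be a multiple of $\alpha$ by proposition \ref{gauss}. As $\partial_u\zeta=0$, this would force $d\zeta=0$, a contradiction. The proof of theorem \ref{main} is complete. \qed

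\smallskip
We do not know whether every frame in part (ii) is of the Gibbons--Hawking form \eqref{GH}.

\section{Complete metrics}\label{sec:complete}

\noindent
We return to an arbitrary Ricci-flat almost K\"ahler $4$-manifold, and set
$$
f=A^aB^a,\qquad |N|^2=\sum_{a,b}|N^a_b|^2,\qquad |DA|^2=|N|^2+2|Q|^2 .
$$
Theorem \ref{complete} follows from a Bochner formula which, once corrected by means of \eqref{K}, controls the whole of $DA$.

\begin{pro}\label{div}
The globally defined vector field
$$
V=\Re\bigl((Y_bf)X_b-2Q\cB\bigr)
$$
satisfies $\dv V\ge3f^2+\frac13|DA|^2$. Moreover $|V|$ and $|df|$ are bounded by $C\sqrt f\,|DA|$, for a universal constant $C$.
\end{pro}

\begin{proof}
The bounds follow from $Y_bf=N^a_bB^a-\bar QA^b$.

For a vector field $Z^aX_a$, equation \eqref{str} gives
$$
d\bigl((Z^1\theta^2-Z^2\theta^1)\w\bar E\bigr)=(X_aZ^a)\,E\w\bar E ,
$$
so its divergence is $X_aZ^a$. The conjugate formula holds for $Z^bY_b$. By \eqref{XA} and the trace of \eqref{XN} over $(c,b)$,
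\begin{align*}
X_bY_bf&=3f^2+|N|^2+2|Q|^2-2\Re\cB Q,\\
Y_b(QB^b)&=\cB Q-2|Q|^2 .
\end{align*}
Since $\cA\bar Q=\ov{\cB Q}$, identity \eqref{K} says $6\Re\cB Q=N^a_b\ov{N^b_a}+8|Q|^2$. Therefore
$$
\dv V=3f^2+|N|^2-\tfrac23N^a_b\ov{N^b_a}+\tfrac23|Q|^2 ,
$$
and $N^a_b\ov{N^b_a}\le|N|^2$ by the Cauchy--Schwarz inequality.
\end{proof}

\emph{Proof of theorem \ref{complete}.}
Integrating proposition \ref{div} against a cut-off gives a scale-invariant estimate, which just fails to be enough. We gain a small power of $f$, in the manner of Schoen, Simon and Yau \cite{SSY}.

Fix $\varepsilon>0$ with $\varepsilon C^2\le\frac16$. For every $\delta>0$,
$$
\dv\bigl((f+\delta)^\varepsilon V\bigr)\ge(f+\delta)^\varepsilon\bigl(3f^2+\tfrac16|DA|^2\bigr).
$$
Let $\chi\ge0$ be Lipschitz with compact support, and put $k=4+2\varepsilon$. Multiply by $\chi^k$, integrate by parts and let $\delta\to0$:
\begin{align*}
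\int\chi^kf^\varepsilon\bigl(3f^2+\tfrac16|DA|^2\bigr)
&\le kC\int\chi^{k-1}|d\chi|\,f^{\varepsilon+1/2}|DA|\\
&\le\tfrac16\int\chi^kf^\varepsilon|DA|^2+C_1\int\chi^{k-2}|d\chi|^2f^{1+\varepsilon}.
\end{align*}
H\"older's inequality, with exponents $\frac{2+\varepsilon}{1+\varepsilon}$ and $2+\varepsilon$, now yields
$$
\int\chi^kf^{2+\varepsilon}\le C_2\int|d\chi|^{4+2\varepsilon}.
$$
As $g$ is complete, we can take $\chi=1$ on a ball $B_R$, supported in the closure of $B_{2R}$, with $|d\chi|\le1/R$. Bishop's volume comparison gives $\operatorname{vol}B_{2R}\le C_3R^4$, so
$$
\int_{B_R}f^{2+\varepsilon}\le C_2C_3\,R^{-2\varepsilon}.
$$
Letting $R\to\infty$ shows that $A=0$, that is, $I$ is integrable. For a closed $4$-frame this makes $g$ flat, as we saw at the end of section \ref{sec:torsion}. \qed

\end{document}
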